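# The number of hypertrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge2$ and every field, we show that the number of $d$-dimensional hypertrees on $n$ labelled vertices is $((\kappa_d+o(1))n)^{\binom{n-1}{d}}$, with an explicit constant $\kappa_d$. We also show that only an exponentially small fraction of them are $d$-collapsible, proving a conjecture of Linial and Peled. Our main tool is that, outside a superexponentially small family, the rank of a sparse boundary matrix over any field is asymptotic to its matching number. This also proves the Łuczak–Peled torsion conjecture below the critical density. Above that density we disprove it.

## 1. Introduction

Fix $d\ge 2$ and put $N=\binom{n-1}{d}$. Our complexes have vertex set $[n]$, dimension at most $d$, and a full $(d-1)$-skeleton. We identify a complex with its set of $d$-faces. For a field $F$, an *$F$-hypertree* is a complex $T$ with $H_d(T;F)=H_{d-1}(T;F)=0$. It has exactly $N$ faces of dimension $d$. Let $\mathcal T_{n,d}(F)$ be the set of $F$-hypertrees.

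### Enumeration

Kalai [K] generalized Cayley's formula to

$$\sum_{T\in\mathcal T_{n,d}(\mathbb Q)}|H_{d-1}(T;\mathbb Z)|^2=n^{\binom{n-2}{d}}.$$

For the unweighted count he obtained

$$\Big(\frac{n}{d+1}\Big)^N\le|\mathcal T_{n,d}(\mathbb Q)|\le\Big(\frac{en}{d+1}\Big)^N.$$

The best previous bounds we know are those of Linial and Peled [LP2]. They replaced $e$ in the upper bound by $e-\varepsilon_d$ for some $\varepsilon_d>0$, and they improved the lower bound. For $d=2$ their bounds place the constant between about $0.751$ and $(e-\varepsilon_2)/3$, where $e/3\approx0.906$. We determine the constant. Define

$$\kappa_d=\min_{s>0}\frac{e^{s/(d+1)}(1-e^{-s})}{s}.$$

Numerically, $\kappa_2\approx0.841$, $\kappa_3\approx0.665$ and $\kappa_4\approx0.540$.

**Theorem 1.** For every $d\ge2$ and every field $F$,
$$\big((\kappa_d-o(1))\,n\big)^N\le|\mathcal T_{n,d}(F)|\le(\kappa_d\, n)^N.$$
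The upper bound holds for all $n>d$, and the $o(1)$ is uniform in $F$.

Repeatedly delete a $d$-face that is the only remaining $d$-face containing some $(d-1)$-face. What is left at the end is the *core*, and the deleted faces form the *mantle*. A complex is *$d$-collapsible* if its core is empty. Linial and Peled conjectured that almost no hypertrees are $d$-collapsible [LP2, Conjecture 1.3], and asked whether the proportion is $e^{-\Omega(n^d)}$. Both statements are true.

**Theorem 2.** There is $\gamma=\gamma(d)>0$ such that, for large $n$ and every field $F$, at most an $e^{-\gamma N}$ fraction of $\mathcal T_{n,d}(F)$ has a core with at most $\gamma N$ faces.

### Rank and torsion

For a sequence $X=(\sigma_1,\dots,\sigma_m)$ of $d$-faces, let $\operatorname{rk}_F(X)$ be the rank of $\partial\sigma_1,\dots,\partial\sigma_m$ over $F$. Let $\nu(X)$ be the largest number of indices $i$ that can be assigned distinct $(d-1)$-faces $\tau_i\subset\sigma_i$. Expanding a nonzero minor shows that $\operatorname{rk}_F(X)\le\nu(X)$.

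**Theorem 3.** For every $K\ge1$ there is $C=C(d,K)$ such that the following holds for large $n$ and every $m\le KN$. All but at most an $e^{-KN}$ fraction of the sequences $X$ of $m$ faces satisfy
$$\operatorname{rk}_F(X)\ge\nu(X)-\frac{CN}{\sqrt{\log n}}\qquad\text{for every field }F.$$

The Linial–Meshulam complex $Y\sim Y_d(n,c/n)$ contains each $d$-face independently with probability $c/n$. We use the following theorem of Linial and Peled [LP1].

> **(LP)** There is an explicit constant $c_d^*$ such that $\dim H_d(Y;\mathbb Q)/N$ converges in probability to an explicit limit, which is zero for $c<c_d^*$ and positive for $c>c_d^*$.

Mészáros [M2] records the conjecture that the normalized Betti numbers have the same limits in positive characteristic. Łuczak and Peled [ŁP] conjectured more: $H_{d-1}(Y_d(n,p);\mathbb Z)$ is asymptotically almost surely (a.a.s.) torsion-free whenever $|np-c_d^*|$ is bounded away from zero. We prove the first conjecture and decide the second for every constant $np\ne c_d^*$.

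**Theorem 4.** Fix $c>0$ and let $Y\sim Y_d(n,c/n)$.

(a) A.a.s., the Betti numbers of $Y$ over any two fields differ by $O(N/\sqrt{\log n})$.

(b) If $c<c_d^*$, then a.a.s. $H_{d-1}(Y;\mathbb Z)$ is torsion-free and, for every field $F$, the space $H_d(Y;F)$ is spanned by boundaries of $(d+1)$-simplices.

(c) If $c>c_d^*$, then $H_{d-1}(Y;\mathbb Z)$ has $2$-torsion with probability bounded away from zero as $n\to\infty$.

The *determinantal* measure on $\mathcal T_{n,d}(\mathbb Q)$ weights $T$ by $|H_{d-1}(T;\mathbb Z)|^2$.

**Corollary 5.** If $T$ is a uniform or determinantal $\mathbb Q$-hypertree, then a.a.s. $H_{d-1}(T;\mathbb Z)$ is generated by $O(N/\sqrt{\log n})$ elements.

For the determinantal measure with $d=2$, Mészáros [M2] proved the bound $o(n^2)$ and asked for an extension to higher dimensions. See [CL] for further work on that case. We claim the corollary as new for the uniform measure and for $d\ge3$.

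### Method

We take two ideas from Gruda and Peled's enumeration of minimally rigid graphs [GP].

The first is that, at exponential scale, linear independence costs nothing beyond an evident combinatorial condition. To prove this it suffices to find many objects of *nearly* full rank, because a closure bound completes them at subexponential cost. The second is to split a basis into core and mantle, and to encode the mantle by a parking function.

In [GP] the core lives on a set of vertices, and all sets of a given size are equivalent. Cores can therefore be counted by degree sequences and borrowed from a random graph. Here the core lives on a set of $(d-1)$-faces, whose shape matters. We replace these two steps by a volume computation and by Theorem 3.

## 2. Notation

Put $k=d+1$. From now on a *face* is a member of $E=\binom{[n]}{k}$ and a *ridge* is a member of $V=\binom{[n]}{d}$. Write $M=|E|$, $R=|V|$ and $D=n-d$. Then

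$$M=\frac{nN}{k}=\frac{DR}{k},\qquad N\le R=(1+o(1))N.$$

Each ridge $\tau$ lies in $D$ faces, and no two of these share a ridge other than $\tau$. The coordinate vector of $\tau$ is $e_\tau$. A set of faces is *independent* over $F$ if its boundaries are linearly independent.

For a complex $S$ we have $\dim H_d(S;F)=|S|-\operatorname{rk}_F(S)$ and $\dim H_{d-1}(S;F)=N-\operatorname{rk}_F(S)$. Ranks depend only on the characteristic, and we write $\operatorname{rk}_p$ for the rank over $\mathbb F_p$.

By the Smith normal form, the $p$-part of the torsion subgroup of $H_{d-1}(S;\mathbb Z)$ needs exactly $\operatorname{rk}_{\mathbb Q}(S)-\operatorname{rk}_p(S)$ generators. The order of the torsion subgroup divides each largest nonzero minor of the boundary matrix. Hadamard's inequality thus gives

$$\prod_p p^{\operatorname{rk}_{\mathbb Q}(S)-\operatorname{rk}_p(S)}\le|\operatorname{Tors}H_{d-1}(S;\mathbb Z)|\le k^{N/2}.\tag{1}$$

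The function minimized in the definition of $\kappa=\kappa_d$ is $\int_0^1e^{s(1/k-x)}dx$. It is strictly convex, has negative derivative at $0$, and tends to infinity. Let $\lambda>0$ be its unique minimizer, and put $\rho=\lambda/(1-e^{-\lambda})>1$. Let $\mu$ be the probability measure on $[0,1]$ with density $\rho e^{-\lambda x}$. The derivative vanishes at $\lambda$, so

$$\int x\,d\mu=\frac1k,\qquad \kappa=\frac{e^{\lambda/k}}{\rho}.\tag{2}$$

## 3. Proof of Theorem 3

We replace the boundary vectors by generic vectors one at a time, as in Lindeberg's method. First we pin a few random coordinates. Pinning was used for the rank of random matrices with prescribed degrees in [CEGHR]. We need a version for the sparse family of $k$-tuples of ridges that bound a face.

Let $W$ be a subspace of $F^V$. A ridge $\tau$ is *frozen* if $e_\tau\in W$. Let $\operatorname{Bad}(W)$ be the set of faces $\sigma$ such that $\partial\sigma\in W$ but some ridge of $\sigma$ is not frozen. For $B\subseteq V$, put $W[B]=W+\operatorname{span}\{e_\tau:\tau\in B\}$. Let $\delta_n=D^{-1/(2d)}$.

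**Lemma 6.** There is a random set $B\subseteq V$, whose law depends only on $n$ and $d$, such that $\mathbb E|B|\le\delta_nR$ and, for every field and every subspace $W$,
$$\mathbb E|\operatorname{Bad}(W[B])|\le2k\delta_nM.$$

*Proof.* Put $J=\lceil1/\delta_n\rceil$. Take $J$ independent random subsets of $V$, each containing every ridge independently with probability $D^{-1/d}=\delta_n^2$. Let $B_j$ be the union of the first $j$ of them, and let $f_j$ be the number of ridges frozen in $W[B_j]$.

Condition on $B_j$. For an unfrozen ridge $\tau$, let $s_\tau\le D$ be the number of faces $\sigma\supset\tau$ with $\partial\sigma\in W[B_j]$. If the next random subset contains the other $d$ ridges of one of these faces, then $\tau$ becomes frozen. These sets of $d$ ridges are disjoint. Hence $\tau$ becomes frozen with probability at least

$$1-(1-1/D)^{s_\tau}\ge\frac{s_\tau}{D}\big(1-(1-1/D)^D\big)\ge\frac{s_\tau}{2D},$$

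where the first inequality is concavity. Every bad face is counted by some $s_\tau$, so

$$\mathbb E|\operatorname{Bad}(W[B_j])|\le2D\,\mathbb E(f_{j+1}-f_j).$$

The sum of the right-hand sides over $0\le j<J$ is at most $2DR=2kM$. Take $B=B_j$ with $j$ uniform in $\{0,\dots,J-1\}$. Then the required bound holds, and $\mathbb E|B|\le(J-1)\delta_n^2R\le\delta_nR$. ∎

*Proof of Theorem 3.* Fix a field $F$. Let $\mathcal X\subseteq E^m$ be invariant under permutations of the coordinates, with $|\mathcal X|\ge e^{-2KN}M^m$. Let $X=(\sigma_1,\dots,\sigma_m)$ be uniform in $\mathcal X$. We first show that

$$\mathbb E[\nu(X)-\operatorname{rk}_F(X)]\le\frac{C'N}{\sqrt{\log n}},\qquad C'=C'(d,K).\tag{3}$$

Put $r=\lceil N/\sqrt{\log n}\rceil$. We may assume that $\ell:=m-r$ is positive.

*Step 1: entropy.* Write $H$ for Shannon entropy and set
$$h_j=\log M-H(\sigma_j\mid\sigma_1,\dots,\sigma_{j-1}).$$
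These numbers are nonnegative and sum to at most $2KN$. They are nondecreasing, by exchangeability and because conditioning reduces entropy. Hence $h_\ell\le2KN/r\le2K\sqrt{\log n}$. By exchangeability again, for each $i\le\ell$,

$$\log M-H\big(\sigma_i\mid(\sigma_j)_{j\le\ell,\,j\ne i}\big)\le2K\sqrt{\log n}.\tag{4}$$

*Step 2: replacement.* Extend $F$ by independent indeterminates $z_{i,\tau}$ for $i\le\ell$ and $\tau\in V$. Set $g_i=\sum_{\tau\subset\sigma_i}z_{i,\tau}e_\tau$. Different matchings contribute different monomials to a minor. So $g_1,\dots,g_\ell$ have rank $\nu(\sigma_1,\dots,\sigma_\ell)\ge\nu(X)-r$.

Take $B$ from Lemma 6, independent of $X$. Let $\varphi_i$ be the rank of

$$\partial\sigma_1,\dots,\partial\sigma_i,\quad g_{i+1},\dots,g_\ell,\quad (e_\tau)_{\tau\in B}.$$

Then $\varphi_0\ge\nu(X)-r$ and $\varphi_\ell\le\operatorname{rk}_F(X)+|B|$.

Let $W_i$ be the span of $\partial\sigma_1,\dots,\partial\sigma_{i-1},g_{i+1},\dots,g_\ell$. We always have $\varphi_{i-1}-\varphi_i\le1$. Equality requires $\partial\sigma_i\in W_i[B]$ and $g_i\notin W_i[B]$, and then $\sigma_i$ is bad for $W_i[B]$. Therefore

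$$\nu(X)-\operatorname{rk}_F(X)\le r+|B|+\sum_{i\le\ell}\mathbf 1\{\sigma_i\in\operatorname{Bad}(W_i[B])\}.\tag{5}$$

*Step 3: bad faces are unlikely.* The set $\operatorname{Bad}(W_i[B])$ is determined by $\Xi=((\sigma_j)_{j\le\ell,\,j\ne i},B)$. Let $\pi$ be the probability that it contains $\sigma_i$. Let $\pi'$ be the probability that it contains an independent uniform face $\sigma'$. Lemma 6 gives $\pi'\le2k\delta_n$.

The relative entropy of $(\sigma_i,\Xi)$ with respect to $(\sigma',\Xi)$ is the left side of (4). By the data-processing inequality it is at least $\pi\log(1/\pi')-\log2$. Thus

$$\pi\le\frac{2K\sqrt{\log n}+\log2}{\log(1/(2k\delta_n))}=O\Big(\frac1{\sqrt{\log n}}\Big).$$

Taking expectations in (5) proves (3).

*Step 4: all fields.* The family of sequences with $\nu-\operatorname{rk}_F>C'N/\sqrt{\log n}$ is permutation invariant. By (3), it has fewer than $e^{-2KN}M^m$ members. Discard these families for $F=\mathbb F_p$ and all primes $p\le n$. This removes at most a fraction $ne^{-2KN}\le e^{-KN}$ of all sequences.

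For the remaining sequences, characteristic zero follows from $\operatorname{rk}_{\mathbb Q}\ge\operatorname{rk}_2$. For $p>n$, inequality (1) gives $\operatorname{rk}_p\ge\operatorname{rk}_{\mathbb Q}-N\log k/(2\log n)$. ∎

## 4. Counting matchable sequences

Let $V_0=\binom{[n-1]}d$, so that $|V_0|=N$. Call $(\sigma_1,\dots,\sigma_N)\in E^N$ *matchable* if there are distinct $\tau_1,\dots,\tau_N\in V_0$ with $\tau_i\subset\sigma_i$.

A $(d-1)$-cycle supported on ridges containing the vertex $n$ is zero. So the boundary vectors of a hypertree stay independent when restricted to $V_0$. Expanding their determinant shows that **every ordering of an $F$-hypertree is matchable**.

In $\mathbb R^{V_0}$ define the simplices and their Minkowski sum

$$\Delta_\sigma=\operatorname{conv}\big(\{0\}\cup\{e_\tau:\tau\in V_0,\ \tau\subset\sigma\}\big),\qquad P=\sum_{\sigma\in E}\Delta_\sigma.$$

Thus $P$ consists of the load vectors that arise when each face distributes at most one unit of mass among its ridges in $V_0$. If $z\in P$ and $0\le y\le z$ coordinatewise, then $y\in P$.

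The next lemma is a case of Postnikov's volume formula [P].

**Lemma 7.** The number of matchable sequences is $N!\operatorname{vol}(P)$.

*Proof.* We use standard properties of mixed volumes [S, §5.1]. First,
$$\operatorname{vol}(P)=\sum_{(\sigma_1,\dots,\sigma_N)\in E^N}\operatorname{MV}(\Delta_{\sigma_1},\dots,\Delta_{\sigma_N}).$$
A term is nonzero only if its bodies contain segments with linearly independent directions. The determinant of these directions then shows that the sequence is matchable.

Conversely, suppose that $(\tau_i)$ is a matching. Each $\Delta_{\sigma_i}$ contains $[0,e_{\tau_i}]$ and is contained in the standard simplex. The coordinate segments have mixed volume $1/N!$, and the standard simplex has volume $1/N!$. By monotonicity the term equals $1/N!$. ∎

**Proposition 8.** We have $((\kappa-o(1))n)^N\le\operatorname{vol}(P)\le(\kappa n)^N$.

*Proof of the upper bound.* Every $x\in P/n$ lies in $[0,1]^{V_0}$ and has coordinate sum at most $M/n=N/k$. Hence

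$$\operatorname{vol}(P/n)\le\int_{[0,1]^{V_0}}e^{\lambda(N/k-\sum_\tau x_\tau)}\,dx=\kappa^N.\qquad∎$$

For the lower bound we need a rule that realizes loads distributed approximately as $\mu$. The quantile function of $\mu$ is

$$q(u)=-\frac1\lambda\log\big(1-(1-e^{-\lambda})u\big)=\sum_{j\ge1}\frac{(1-e^{-\lambda})^j}{j\lambda}u^j,\qquad0\le u\le1.$$

It is strictly increasing and convex, with $q(0)=0$ and $q(1)=1$. Since $q'=e^{\lambda q}/\rho$, the identities (2) give

$$\int_0^1q(u)\,du=\frac1k,\qquad\int_0^1\log q'(u)\,du=\log\kappa.\tag{6}$$

Every integer power of $u$ is convex on $(0,1]$, so $q(u)/u^d$ is convex there. It equals $1$ at $u=1$. Consequently $\{u\in(0,1]:q(u)\le u^d\}$ is an interval containing $1$. So $q(u)-u^d$ is first positive and then nonpositive, and by (6) its integral is zero. It follows that

$$k\int_s^1q(u)\,du\le1-s^k\qquad(0\le s\le1).\tag{7}$$

Fix an integer $L\ge1$. Put $b_0=0$ and $b_i=L\int_{(i-1)/L}^{i/L}q(u)\,du$ for $i\in[L]$. The next lemma is an instance of Border's criterion for auctions [B].

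**Lemma 9.** There is a function $w(i_1;i_2,\dots,i_k)\ge0$ on $[L]^k$, symmetric in its last $d$ arguments, such that:

1. $\sum_{j=1}^kw\big(i_j;(i_l)_{l\ne j}\big)\le1$ for every tuple $(i_1,\dots,i_k)$;
2. for every $i$, the average of $w(i;\cdot)$ over $[L]^d$ is $b_i$.

*Proof.* Give each tuple in $[L]^k$ one unit of supply, which it may send to the types $i\in[L]$ occurring in it. Give type $i$ the demand $kL^db_i$. By (7), a set of $(1-s)L$ types has total demand at most

$$kL^k\int_s^1q(u)\,du\le L^k(1-s^k).$$

The right side is the number of tuples containing a type from that set. By the fractional form of Hall's theorem, some flow meets every demand exactly.

Average this flow over permutations of the $k$ coordinates. Divide the amount that a tuple sends to type $i$ equally among its coordinates of type $i$, and let $w$ be the share of the first coordinate. Property 1 is the supply constraint. By symmetry, the first coordinate accounts for a $1/k$ fraction of each demand, which gives property 2. ∎

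*Proof of the lower bound in Proposition 8.* Give the ridges $\tau\in V_0$ independent uniform types $t_\tau\in[L]$. Let each face contained in $[n-1]$ distribute mass among its ridges according to $w$, and let the other faces distribute nothing. This produces a point $z\in P$.

Given $t_\tau$, the load $z_\tau$ is a sum of $n-k$ variables in $[0,1]$, each of mean $b_{t_\tau}\ge b_1>0$. They are independent, because the faces through $\tau$ share no other ridge. Put $n'=n-n^{2/3}$. By Hoeffding's inequality and a union bound, a.a.s. $z_\tau\ge n'b_{t_\tau}$ for all $\tau$. In that case $P$ contains the box

$$\prod_{\tau\in V_0}\big(n'b_{t_\tau-1},\,n'b_{t_\tau}\big].$$

By the law of large numbers, this box a.a.s. has volume $(n'/L)^Ne^{(s_L+o(1))N}$, where

$$s_L=\frac1L\sum_{i=1}^L\log\big(L(b_i-b_{i-1})\big).$$

The boxes of the $L^N$ type vectors are pairwise disjoint. Hence $\operatorname{vol}(P)\ge n^Ne^{(s_L-o(1))N}$ for each fixed $L$.

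Convexity gives $Lb_1\ge q'(0)/2$, and $L(b_i-b_{i-1})\ge q'((i-2)/L)$ for $i\ge2$. Since $\log q'$ is continuous on $[0,1]$, equation (6) yields $\liminf_{L\to\infty}s_L\ge\log\kappa$. ∎

## 5. Proof of Theorem 1

Each hypertree gives $N!$ matchable sequences. Lemma 7 and Proposition 8 therefore give
$$|\mathcal T_{n,d}(F)|\le\operatorname{vol}(P)\le(\kappa n)^N.$$

For the lower bound, let $\mathcal I_j$ be the family of independent sets of $j$ faces over $F$. The number of matchable sequences is

$$N!\operatorname{vol}(P)\ge\big((k\kappa-o(1))/e\big)^NM^N.$$

Choose $K=K(d)\ge1$ so that this is at least $2e^{-KN}M^N$ for large $n$. Matchable sequences have $\nu=N$. By Theorem 3, at least half of them have rank at least $N-r$, where $r=\lceil CN/\sqrt{\log n}\rceil$.

Each such sequence contains a member of $\mathcal I_{N-r}$. A given set of $N-r$ faces is contained in at most $(N!/r!)M^r$ sequences. Hence

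$$|\mathcal I_{N-r}|\ge\frac12\operatorname{vol}(P)\,\frac{r!}{M^r}.\tag{8}$$

We complete these sets as in [GP, §2], using the closure bound from [LP2, §3]. Let $S\in\mathcal I_j$. The faces through a fixed vertex are independent, so at most $j$ of them have their boundary in the span of the boundaries of $S$. Summing over vertices, at most $nj/k=Mj/N$ faces have their boundary in that span. Every other face extends $S$ to a member of $\mathcal I_{j+1}$. Thus

$$(j+1)\,|\mathcal I_{j+1}|\ge\frac{M(N-j)}N\,|\mathcal I_j|.$$

Multiply these inequalities for $N-r\le j<N$ and apply (8):

$$|\mathcal T_{n,d}(F)|=|\mathcal I_N|\ge|\mathcal I_{N-r}|\frac{M^rr!}{N^{2r}}\ge\frac12\operatorname{vol}(P)\Big(\frac r{eN}\Big)^{2r}.$$

Since $r=o(N)$, the last factor is $e^{-o(N)}$. Proposition 8 finishes the proof. ∎

## 6. Cores and mantles: proof of Theorem 2

For $I\subseteq V$, let $e(I)$ be the number of faces all of whose ridges lie in $I$. For $x\in\mathbb R^V$, write $x(I)=\sum_{\tau\in I}x_\tau$. We first prove an inequality for typical load vectors. We then show that the parking function of a large mantle violates it.

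**Lemma 10.** There are constants $0<\eta<\varepsilon<1$ and $\zeta>0$, depending only on $d$, with the following property for large $n$. If $(x_\tau)_{\tau\in V}$ are independent with law $\mu$, then with probability at least $1-e^{-\zeta N}$,
$$x(I)>\frac{e(I)}n+\eta R\qquad\text{for every }I\subseteq V\text{ with }|I|=\lfloor\varepsilon R\rfloor.$$

*Proof.* We use the bound $\mu([0,t])\le\rho t$. Set

$$\theta=\frac1{4d\rho^2},\qquad\varepsilon=\Big(\frac\theta4\Big)^d,\qquad\eta=\frac{\varepsilon^2}{40\rho}.$$

Call a face *light* if one of its ridges has value less than $\theta$. Charge each light face to its ridge of largest value, breaking ties by a fixed order. Let $c_\tau$ be the number of faces charged to $\tau$.

If a face is charged to $\tau$, then one of its other $d$ ridges has value less than $\theta$, and the remaining $d-1\ge1$ have value at most $x_\tau$. Given $x_\tau$, this has probability at most $d\rho\theta\cdot\rho x_\tau=x_\tau/4$. So, given $x_\tau$, the variable $c_\tau$ is binomial with mean at most $nx_\tau/4$ and variance at most $n$. Hence

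$$Z=\sum_{\tau\in V}\max\Big\{0,\frac{c_\tau}n-\frac{x_\tau}4\Big\}\qquad\text{satisfies}\qquad\mathbb EZ\le\frac R{\sqrt n}.$$

Changing one $x_\tau$ affects the charging of at most $n$ faces, so it changes $Z$ by at most $3$. By the inequalities of McDiarmid and Chernoff, the following two events hold with probability $1-e^{-\Omega(N)}$:

- $Z\le\eta R$;
- at most $\varepsilon R/2$ ridges have value below $\varepsilon/(4\rho)$.

Assume both, and let $|I|=\lfloor\varepsilon R\rfloor$. The second event gives
$$x(I)\ge\Big(\frac{\varepsilon R}2-1\Big)\frac{\varepsilon}{4\rho}>4\eta R.$$

The light faces counted by $e(I)$ number at most $\sum_{\tau\in I}c_\tau\le n(x(I)/4+Z)$. The other faces are counted by $e(I')$, where $I'=\{\tau\in I:x_\tau\ge\theta\}$. The Loomis–Whitney inequality, applied to ordered faces, gives $(k!\,e(I'))^d\le(d!\,|I'|)^k$. Since $d!\,|I'|\le\varepsilon n^d$, we get

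$$e(I')\le\varepsilon^{1/d}n|I'|=\frac{n\theta|I'|}4\le\frac{n\,x(I)}4.$$

Altogether $x(I)-e(I)/n\ge x(I)/2-Z>\eta R$. ∎

For $A\subseteq V$, an *$A$-mantle* is a map $f:V\setminus A\to E$ with $\tau\subset f(\tau)$ that is acyclic in the following sense. For some ordering of $V\setminus A$, every ridge of $f(\tau)$ other than $\tau$ lies in $A$ or precedes $\tau$.

**Lemma 11.** If $n$ is large and $a=|A|\le\eta R$, then the number of $A$-mantles is at most $n^{R-a}\kappa^Ne^{\lambda a-\zeta N}$.

*Proof.* We adapt the parking-function encoding of [GP, Lemma 3.1]. Fix an order on $E$. Start with $I=A$, no face examined, and a counter at zero for each $\tau\notin A$. Repeat the following step as long as possible.

> Take the first unexamined face $\sigma$ that has exactly one ridge $\tau$ outside $I$. Mark $\sigma$ examined and increase the counter of $\tau$ by one. If $\sigma=f(\tau)$, add $\tau$ to $I$.

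The process ends with $I=V$. Otherwise, let $\tau$ be the earliest missing ridge in an acyclic ordering. It is the only ridge of $f(\tau)$ outside the final set $I$. So $f(\tau)$ was examined, and at that moment $\tau$ was added, a contradiction.

Let $y_\tau\in\{1,\dots,D\}$ be the final counter of $\tau$. The vector $y$ determines $f$. Indeed, we can rerun the process, replacing the test "$\sigma=f(\tau)$" by "the counter of $\tau$ has reached $y_\tau$".

Each face is examined at most once. Once $\tau$ belongs to $I$, every face counted by $y_\tau$ has all its ridges in $I$. So every set $I$ occurring in the process satisfies the parking condition

$$\sum_{\tau\in I\setminus A}y_\tau\le e(I).\tag{9}$$

These sets include $V$ and a set of size $\lfloor\varepsilon R\rfloor$.

Associate with $f$ the box
$$[0,1]^A\times\prod_{\tau\notin A}\Big(\frac{y_\tau-1}n,\frac{y_\tau}n\Big]\subseteq[0,1]^V.$$
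The boxes of different mantles are disjoint, and each has volume $n^{-(R-a)}$. By (9), each point $x$ of the box satisfies $x(I)\le e(I)/n+a$ for some $I$ of size $\lfloor\varepsilon R\rfloor$. Hence all the boxes lie in the exceptional event of Lemma 10.

Also, (9) for $I=V$ gives $x(V)\le N/k+a$. By (2), the density of $\mu^{\otimes V}$ on each box is therefore
$$\rho^Re^{-\lambda x(V)}\ge\kappa^{-N}e^{-\lambda a}.$$
The total measure of the boxes is at most $e^{-\zeta N}$, and the bound follows. ∎

*Proof of Theorem 2.* Let $T$ have $N$ faces and a core with $j\le\gamma N$ faces. Fix a deletion sequence. Pair each deleted face with a ridge that lay in no other remaining face when it was deleted. These $N-j$ ridges are distinct.

Let $A$ be the set of unpaired ridges, so $a=|A|=R-N+j$. A paired ridge lies in no face deleted later. The pairing is therefore an $A$-mantle, with the reverse deletion order as its acyclic ordering.

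The complex $T$ is determined by its core, the set $A$, and this mantle. For small $\gamma$ and large $n$ we have $a\le2\gamma N\le\eta R$. By Lemma 11 and $M\le nN$, the number of such $T$ is at most

$$\binom Mj\binom Ra\,n^{N-j}\kappa^Ne^{\lambda a-\zeta N}\le(\kappa n)^Ne^{-\zeta N}\cdot\frac{N^j}{j!}\binom Ra e^{\lambda a}.$$

The product of the last three factors is at most $e^{O(\gamma\log(1/\gamma))N}$. Choose $\gamma\le\zeta/2$ so small that this is at most $e^{\zeta N/3}$. Summing over $j$ and dividing by the lower bound of Theorem 1 gives a fraction at most $e^{-2\zeta N/3+o(N)}\le e^{-\gamma N}$. ∎

## 7. Torsion in random complexes

### Proof of Corollary 5

A $\mathbb Q$-hypertree $T$ has $\nu(T)=N$, and $H_{d-1}(T;\mathbb Z)$ needs $\max_p(N-\operatorname{rk}_p(T))$ generators. By Theorem 3, this exceeds $CN/\sqrt{\log n}$ for at most
$$e^{-KN}M^N/N!\le(e^{1-K}n/k)^N$$
hypertrees. For large $K$, Theorem 1 shows that these form a vanishing fraction of all hypertrees.

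Under the determinantal measure, (1) and Kalai's formula bound the probability of each hypertree by $k^Nn^{-\binom{n-2}d}=(k/n)^Ne^{o(N)}$. So the exceptional hypertrees again have probability $o(1)$ if $K>1$. ∎

### Proof of Theorem 4(a)

Sample a Poisson number of independent uniform faces, with mean $-M\log(1-c/n)=O(N)$. The set of faces obtained has law $Y_d(n,c/n)$, and repetitions do not change ranks. Condition on the number of samples and apply Theorem 3 with $K$ large. A.a.s., the ranks over all fields are within $O(N/\sqrt{\log n})$ of the same number $\nu$. ∎

### Proof of Theorem 4(b)

An *$F$-circuit* is a minimal dependent set of faces over $F$. Call it *long* if it is not the boundary of a $(d+1)$-simplex. We use the following result [ALŁM, Theorem 4.1].

> For every $c>0$ there is $\delta>0$ such that a.a.s. the following holds in $Y_d(n,c/n)$. Every nonempty set of at most $\delta n^d$ faces in which no ridge lies in exactly one face contains the boundary of a $(d+1)$-simplex.

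(It is stated there for minimal such sets, which is equivalent.) No ridge lies in exactly one face of a circuit. So a.a.s. every long circuit, over every field, has more than $\delta n^d$ faces.

Choose $c<c'<c_d^*$. Obtain $Y$ from $Y'\sim Y_d(n,c'/n)$ by keeping each face independently with probability $c/c'$. By the preceding paragraph, (LP) and part (a), a.a.s. $Y'$ has these properties:

- $|Y'|=O(N)$;
- all long circuits have more than $\delta n^d$ faces;
- $\dim H_d(Y';F)=o(N)$, uniformly in $F$.

Condition on such a $Y'$, fix $F$, and put $h=\dim H_d(Y';F)$. The cycles supported on a given circuit form a line in $H_d(Y';F)$. This line is cut out by the vanishing of some $h-1$ coordinates. Hence there are at most $\binom{|Y'|}{h-1}\le e^{o(N)}$ circuits, and

$$\mathbb P(Y\text{ contains a long }F\text{-circuit}\mid Y')\le e^{o(N)}(c/c')^{\delta n^d}=e^{-\Omega(N)},\tag{10}$$

uniformly in $F$.

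Taking $F=\mathbb Q$ shows that, at any fixed subcritical density, there is a.a.s. no long $\mathbb Q$-circuit, as was known from [LP1]. So we may also assume this of $Y'$.

We may further assume that no two simplex boundaries in $Y'$ share a face. Such a pair has $d+3$ vertices and $2d+3$ faces, so the expected number of pairs is $o(1)$. The simplex boundaries then form a basis of $H_d(Y';\mathbb Q)$ with disjoint supports.

If $\operatorname{rk}_p(Y')=\operatorname{rk}_{\mathbb Q}(Y')$, they also form a basis of $H_d(Y';\mathbb F_p)$, and $Y'$ has no long $\mathbb F_p$-circuit. By (1), there are only $O(N)$ other primes. A union bound over them in (10) shows that a.a.s. $Y$ has no long circuit over any field.

Cycles supported on circuits span the cycle space, so simplex boundaries span $H_d(Y;F)$. The circuits of $Y$ are the same over all fields, so its rank does not depend on the field. Thus $H_{d-1}(Y;\mathbb Z)$ is torsion-free. ∎

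### Proof of Theorem 4(c)

The torsion comes from a five-vertex Möbius strip. Mészáros [M1] used such small configurations to find $2$-torsion in determinantal $2$-hypertrees.

Say that a complex *spans* a face $\sigma$ if $\partial\sigma$ is a mod $2$ boundary in it. Let $s=s(n)$ be the probability that $Y$ spans a given face. The dimension of $H_d(Y;\mathbb F_2)$ is at most the number of $\sigma\in Y$ spanned by $Y\setminus\{\sigma\}$. Hence

$$\mathbb E\dim H_d(Y;\mathbb Q)\le\mathbb E\dim H_d(Y;\mathbb F_2)\le M\cdot\frac cn\cdot s=\frac{cNs}k.$$

By (LP), $s$ is bounded away from zero.

*The configuration.* A *placement* consists of a set $U$ of $d-2$ vertices and five further distinct vertices $v_i$, $i\in\mathbb Z/5$. Put

$$\sigma_i=\{v_i,v_{i+1},v_{i+2}\}\cup U,\qquad\tau_i=\{v_i,v_{i+1}\}\cup U,$$

oriented in the order written, with a fixed order on $U$. The restriction of $\partial\sigma_i$ to the five ridges $\tau_j$ is $e_{\tau_i}+e_{\tau_{i+1}}$. This $5\times5$ matrix has determinant $2$. The mod $2$ cycle $z=\sum_i\partial\sigma_i$ has at most $5k$ ridges in its support, and none of them is a $\tau_j$.

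Call the placement *good* if:

- the faces of $Y$ containing some $\tau_j$ are exactly $\sigma_0,\dots,\sigma_4$; and
- $z$ is a mod $2$ boundary in $Y^-=Y\setminus\{\sigma_0,\dots,\sigma_4\}$.

A good placement forces $2$-torsion, because

$$\operatorname{rk}_{\mathbb Q}(Y)=\operatorname{rk}_{\mathbb Q}(Y^-)+5>\operatorname{rk}_2(Y^-)+4\ge\operatorname{rk}_2(Y).$$

*The probability of being good.* Fix a placement, and let $A$ be the event that no face of $Y$ contains any $\tau_j$. Then $\mathbb P(A)\ge(1-c/n)^{5n}=\Omega(1)$. For a vertex $v$ outside the placement, coning gives

$$z=\sum_{\tau\in\operatorname{supp}z}\partial(\tau\cup\{v\})\pmod 2.$$

We claim that each face $\sigma=\tau\cup\{v\}$ in this sum satisfies

$$\mathbb P(Y\text{ spans }\sigma\mid A)=s+o(1).\tag{11}$$

Exactly three vertices of the placement lie outside $\sigma$, and each $\tau_j$ contains at least one of them. Move these three vertices to $m=\lfloor(n-k)/3\rfloor$ disjoint triples, by permutations fixing $\sigma$ pointwise. This gives copies $A_1,\dots,A_m$ of $A$, defined by pairwise disjoint sets of five ridges.

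At most $25$ faces are relevant to both of two such events, so their covariance is $O(1/n)$. Thus $\bar A=m^{-1}\sum_i\mathbf 1_{A_i}$ has variance $O(1/n)$. By symmetry and the Cauchy–Schwarz inequality,

$$\mathbb P(Y\text{ spans }\sigma,\ A)=\mathbb E\big[\mathbf 1\{Y\text{ spans }\sigma\}\,\bar A\big]=s\,\mathbb P(A)+O(n^{-1/2}).$$

This proves (11).

Conditional on $A$, the remaining faces are independent, and spanning a face is an increasing event. By Harris's inequality, $z$ is a mod $2$ boundary with conditional probability at least $(s-o(1))^{5k}$. Requiring the five faces $\sigma_i$ to be present instead of absent multiplies the probability by $(c/(n-c))^5$. So each placement is good with probability $\Omega(n^{-5})$.

*Second moment.* Let $G$ be the number of good placements. There are $\Theta(n^{d+3})$ placements, so $\mathbb EG=\Omega(n^{d-2})$. Two placements that share $j$ faces share at least $j$ vertices. Therefore

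$$\mathbb EG^2\le\sum_{j=0}^5O\big(n^{2(d+3)-j}\big)(c/n)^{10-j}=O(n^{2d-4}).$$

Hence $\mathbb P(G>0)\ge(\mathbb EG)^2/\mathbb EG^2=\Omega(1)$. ∎
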